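# Modulational instability of Stokes waves with arbitrary vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Benjamin–Feir instability criterion for small periodic gravity waves on an arbitrary smooth shear current of finite depth without stagnation, for the full free-surface Euler equations. The criterion is sharp for monotone currents without inflection points, away from explicit degenerate cases. When the group velocity equals the current speed at some depth, the index is in general not real. The wave is then unstable on a band of Floquet exponents that does not shrink with the amplitude. As a consequence, the recently proved suppression of the instability by constant vorticity can be destroyed by arbitrarily small changes of the vorticity.

## 1. Introduction

**Known results.** For irrotational Stokes waves, the instability found by Benjamin and Feir [1] was proved by Bridges and Mielke [2] in finite depth and by Nguyen and Strauss [3] in infinite depth. Berti, Maspero and Ventura [4] described the full spectrum near the origin; see also Hur and Yang [5].

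Constant vorticity was treated in 2026 by Chen and Nguyen [6, 7], Fan and Sun [8], and Hsiao, Hur and Yang [9]. These works confirm the prediction of Thomas, Kharif and Manna [10]. With gravity and wavenumber equal to one, [7] proves that there is no Benjamin–Feir instability if the depth is below $1.3627\ldots$, or if the vorticity is at least $2/\sqrt3$.

For general vorticity the waves are known to exist [11], and there are formal envelope equations [12, 13]. The rigorous results concern other questions: formal stability under co-periodic perturbations [14], and instability inherited from an unstable current (Hur and Lin [15]). To my knowledge, no modulational criterion has been proved for finite-depth Stokes waves with non-constant smooth vorticity. There are two obstacles. The equations do not reduce to the surface, and the origin lies in the essential spectrum, so there is no finite-rank spectral projection.

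**What is new.**

- Theorem 1 gives an instability criterion for arbitrary smooth currents, with no smallness assumption on the vorticity. It includes a critical-level instability that is absent for constant vorticity.
- Theorem 2 is the converse for monotone currents without inflection points.
- Corollary 3 determines the sign of the index for long waves on every current, and for short waves on every current that is fastest at the surface.
- Corollary 4 shows that both stability thresholds of [7] fail for nearly constant vorticity.

**Method.** I use the key idea of [6, 7]. Symmetry and parity force entries of a reduced matrix to vanish to all orders in the amplitude. One can then rescale the eigenvalue by the Floquet exponent, divide the determinant by a power of that exponent, and split off a quadratic factor. A similar division is used for two-layer flows in [16].

Here the idea is applied to a Schur complement in the stream function and action-angle variables of [15]. The new step is to treat the singular mean-flow operator as an independent Banach-space parameter, and to restore its value by a fixed point argument. The critical-level mechanism has formal precursors in nonlinear Landau damping [17] and in the induced scattering of waves by a current [18].

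## 2. Setting and results

### The waves

Let $U\in C^\infty[0,d]$ be the current and $g>0$ the gravity. All forms below are complex bilinear. On $Y=\{f\in H^1(0,d):f(0)=0\}$ put
$$D_{\kappa,\sigma}(f,\chi)=\int_0^d(U-\sigma)^2(f'\chi'+\kappa^2f\chi)\,dz-gf(d)\chi(d).$$
For $\sigma>\max U$, let $m(\kappa,\sigma)$ be the minimum of $D_{\kappa,\sigma}(f,f)$ over real $f$ with $f(d)=1$. It is analytic and strictly increasing in $\kappa^2$ and in $\sigma$. The form $D_{\kappa,\sigma}$ is degenerate exactly when $m=0$.

Fix $k>0$ and $c>\max U$ with $m(k,c)=0$, and let $\xi$ be the minimizer. Put
$$V=U-c,\qquad E=\xi'^2+k^2\xi^2,\qquad A=\partial_\sigma m(k,c)=-2\int_0^dVE\,dz>0.$$
Then $(V^2\xi')'=k^2V^2\xi$. The equation $m(\kappa,c(\kappa))=0$ defines the frequency $\Omega(\kappa)=\kappa c(\kappa)$. Write $c_g=\Omega'(k)$ and $\Omega''=\Omega''(k)$. Since $c-c_g=2k^2A^{-1}\int V^2\xi^2$, we have $\min U<c_g<c$.

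Work in the frame of the wave. Let $L=2\pi/k$, and let $\langle\cdot\rangle$ be the mean over one period in $x$. Label the streamlines $y=h(x,z)$ by $z\in[0,d]$, with $h(x,0)=0$. The velocity is $(u,v)=(\psi_y,-\psi_x)$, where
$$\psi(x,h(x,z))=\int_0^zV_\varepsilon,\qquad \Delta\psi=\omega_\varepsilon(z),\qquad \tfrac12|\nabla\psi|^2+gh=\text{const on }z=d.$$
A *Stokes family* is a family of such solutions, smooth in $(\varepsilon,x,z)$, even and $L$-periodic in $x$, with
$$h_\varepsilon=z+\varepsilon\xi(z)\cos kx+O(\varepsilon^2),\qquad V_0=V,\qquad\omega_0=U'.$$
We also require that $\varepsilon\mapsto-\varepsilon$ acts as the shift by $L/2$.

Such families exist by the Crandall–Rabinowitz argument of [11]. One may take $\omega_\varepsilon=U'$ and $V_\varepsilon=U-c_\varepsilon$. The even kernel is simple because $m(nk,c)\ne0$ for $n=0,2,3,\dots$, and transversality is $A\neq0$. The results hold for every Stokes family.

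A *normal mode* is a nonzero smooth solution of the linearized Euler equations of the form $e^{\lambda t+i\mu x}$ times $L$-periodic functions. We call $\lambda$ an eigenvalue. The wave is *modulationally stable* if, for some $r>0$, no normal mode has $\operatorname{Re}\lambda>0$, $|\lambda|<r$ and $0<|\mu|<r$. Otherwise it is *modulationally unstable*. By conjugation we may take $\mu>0$.

### The index

Define
$$\ell(\chi)=\int_0^dV^2\big[(3\xi'^2-k^2\xi^2)\chi'+4k^2\xi\xi'\chi\big]dz,\qquad K=\int_0^dV^2\xi'^2(k^2\xi^2+3\xi'^2)\,dz.$$
Let $\zeta\in Y$ solve $D_{2k,c}(\zeta,\cdot)=\ell/4$. For complex $\sigma$ outside the range of $U$ put
$$G_\sigma=2(\sigma-c)VE-V^2(k^2\xi^2+3\xi'^2),\qquad I_n(\sigma)=\int_0^d\frac{G_\sigma^{\,n}}{(U-\sigma)^2}\,dz,$$
$$B=1-gI_0,\qquad \mathcal M=I_2+gI_1^2/B.$$
The equation $B=0$ is Burns' condition for long waves [19]. A *critical level* is a point $z_j$ with $U(z_j)=c_g$. We assume:

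**(H)** $\Omega''\ne0$; every critical level lies in $(0,d)$ and has $U'(z_j)\ne0$; and $B(c_g+i0)\neq0$.

If $c_g>\max U$, only the first condition is a restriction. Indeed $m(0,c)=1/I_0(c)-g<0$, so $B(c_g)<B(c)<0$.

The **index** is
$$\Gamma=\Omega''\nu,\qquad \nu=\frac{k}{2A}\Big[\ell(\zeta)+\tfrac12\mathcal M(c_g+i0)-K\Big].\tag{1}$$
As a check, for $U=0$, $g=k=1$ and $d=1.363$, the three terms in the bracket are approximately $2.102$, $-0.394$ and $-1.707$. Their near cancellation agrees with the classical threshold.

Write $G=G_{c_g}$ and $C_0=-(gI_1/B)(c_g+i0)$. Section 3 shows that
$$\operatorname{Im}\nu=-\frac{\pi k}{4A}\sum_j\frac{U''(z_j)}{|U'(z_j)|^3}\,|G(z_j)-C_0|^2.\tag{2}$$
If there is a single critical level $z_1$, then $G(z_1)-C_0=\Lambda/B(c_g+i0)$, where
$$\Lambda=G(z_1)+g\int_0^d\frac{G-G(z_1)}{(U-c_g)^2}\,dz\in\mathbb R.\tag{3}$$

### Results

**Theorem 1.** Assume (H), and put $\Delta^0=\Gamma\varepsilon^2+\frac14\Omega''^2\mu^2$. There are $r,\varepsilon_0,\mu_0>0$ such that, for $0<|\varepsilon|<\varepsilon_0$ and $0<\mu<\mu_0$, the eigenvalues in the disc $|\lambda-i\mu(c-c_g)|<r\mu$ behave as follows.

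**(a)** If $\operatorname{Im}\Gamma\neq0$, exactly one has positive real part. As $(\varepsilon,\mu)\to0$,
$$\operatorname{Re}\lambda=(1+o(1))\,\mu\,\big|\operatorname{Im}\sqrt{\Delta^0}\big|\asymp\frac{\mu\varepsilon^2}{|\varepsilon|+\mu}.$$

**(b)** If $\Gamma<0$, the same holds for $\mu\le|\Gamma|^{1/2}|\varepsilon|/|\Omega''|$.

**(c)** If $c_g>\max U$, then $\Gamma$ is real and the eigenvalues are $-i\mu(p\pm\sqrt\Delta)$. Here $p$ and $\Delta$ are smooth and real, with
$$p=c_g-c+O(\varepsilon^2+\mu^2),\qquad\Delta=\Delta^0+O\big((\varepsilon^2+\mu^2)^2\big).$$
For $\Gamma>0$ both eigenvalues are imaginary. For $\Gamma<0$ one of them is unstable exactly when $\mu<\mu_*(\varepsilon)$, where $\mu_*(\varepsilon)\sim2|\Gamma|^{1/2}|\varepsilon|/|\Omega''|$.

In particular, **if $\Gamma\notin[0,\infty)$, all sufficiently small Stokes waves are modulationally unstable.**

**Theorem 2.** Suppose $U'$ and $U''$ do not vanish on $[0,d]$, $c_g>\max U$, and $\Gamma>0$. Then all sufficiently small Stokes waves are modulationally stable, with $r$ independent of $\varepsilon$.

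For these currents, under (H), we obtain a classification. Without a critical level, small waves are unstable if $\Gamma<0$ and stable if $\Gamma>0$. With a critical level, they are unstable whenever $\Lambda\neq0$.

**Corollary 3.**

(i) For every $U$ and all sufficiently small $k$, (H) holds, $c_g>\max U$, and $\Gamma>0$.

(ii) There are absolute constants $d_0,\delta_0>0$ with the following property. If $U(d)=\max U$, $kd\ge d_0$ and $\|U'\|_\infty\le\delta_0\sqrt{gk}$, then a Stokes family exists, (H) holds, $c_g>\max U$, and $\Gamma<0$.

For example, on the logarithmic current $U=u_*\log(1+z/z_0)$ with any $u_*,z_0>0$, small long waves are modulationally stable and small short waves are unstable.

**Corollary 4.** Let $g=k=1$ and fix any $d>0$. The set of $\gamma>0$ for which $U_\gamma=\gamma(d-z)$ satisfies $c_g<\gamma d<c$ contains an open interval with right endpoint
$$\gamma_d=\Big(\frac{\tanh d}{d(d-\tanh d)}\Big)^{1/2}.$$
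For all but finitely many $\gamma$ in this set, Theorem 1(a) applies to every smooth $U$ that is sufficiently $C^1$-close to $U_\gamma$ and has $U''$ nowhere zero.

Thus instability occurs at every depth, for instance on $U_\gamma\pm\delta z^2$ with arbitrarily small $\delta>0$. Since $\gamma_d\to\infty$ as $d\to0$, it also occurs at arbitrarily large vorticity.

All results concern linear stability. They do not cover waves with stagnation points, which [6–9] allow for constant vorticity, or the degenerate cases excluded above.

## 3. The imaginary part of the index

Let $R=V^2(k^2\xi^2-\xi'^2)$. The equation for $\xi$ gives $R'=2U'VE$. Hence
$$G=R-2(U-c_g)VE,\qquad G'=-2(U-c_g)(VE)'.\tag{4}$$
So $G'(z_j)=0$, and the integrand in (3) is bounded.

Let $f$ be smooth and real. By the Plemelj formula, $\int f(U-\sigma)^{-1}$ is smooth up to the real axis near $c_g$. Its boundary value from above has imaginary part $\pi\sum_{U(z)=\sigma}f/|U'|$. Differentiating in $\sigma$ shows that the limits in (1) exist. Using $G'(z_j)=0$, it also gives
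$$\operatorname{Im}I_n(c_g+i0)=-\pi\sum_j\frac{G(z_j)^nU''(z_j)}{|U'(z_j)|^3}.\tag{5}$$
Since $I_1=C_0I_0-C_0/g$, we have
$$\mathcal M=I_2-2(\operatorname{Re}C_0)I_1+|C_0|^2I_0-|C_0|^2/g.$$
With (5) this proves (2). For a single level, $B\,(G(z_1)-C_0)=G(z_1)+g(I_1-G(z_1)I_0)=\Lambda$.

## 4. The spectral problem

### A scalar formulation

Write $\omega=\omega_\varepsilon$. From now on $\partial_x$ is taken at fixed $z$, while $\nabla$ and the Laplacian are the physical operators. On the surface let $\partial_N=(-h_x,1)\cdot\nabla$ and $a=-P_y$, where $P$ is the steady pressure. At $\varepsilon=0$ we have $a=g$.

Let $\phi$ be the stream function of a normal mode, normalized to vanish on the bottom, and let $w$ be its surface displacement. On each streamline define
$$T=(\lambda+\partial_x\circ u)^{-1}\partial_x,$$
acting on functions with Floquet exponent $\mu$. The kinematic condition is $\lambda w+\partial_x(uw+\phi)=0$, that is, $w=-T\phi$.

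Since $uh_z=V_\varepsilon(z)$, the linearized vorticity equation is
$$(\lambda+\partial_x\circ u)(h_z\Delta\phi)=\omega'\partial_x\phi.$$
Write the momentum equation as
$$\mathbf u_t-\Delta\psi\,\nabla\psi+\nabla(P+gy+\tfrac12|\mathbf u|^2)=0.\tag{6}$$
On the surface the pressure perturbation equals $aw$. The tangential part of the linearization of (6) is therefore
$$\lambda\partial_N\phi-\omega\,\partial_x\phi+\partial_x(aw+u\,\partial_N\phi)=0.$$
We obtain
$$h_z\Delta\phi=\omega'T\phi,\qquad\partial_N\phi=\omega T\phi+TaT\phi\ \text{ on }z=d,\qquad\phi=0\ \text{ on }z=0.\tag{7}$$

Conversely, let $\phi$ solve (7) with $0<\mu<k$. Its linearized acceleration is curl-free. Since $e^{i\mu L}\ne1$, it determines a unique pressure with exponent $\mu$. The surface condition follows because $\partial_x$ is injective on such functions. So (7) is equivalent to the normal mode problem whenever $T$ is defined, and in particular when $\operatorname{Re}\lambda\neq0$.

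Let $X$ be the space of $L$-periodic $H^1$ functions on $\mathbb R\times(0,d)$ that vanish at $z=0$. For $\phi\in e^{i\mu x}X$ and $\chi\in e^{-i\mu x}X$, the weak form of (7) is
$$Q(\phi,\chi)=\Big\langle\int_0^d(h_z\nabla\phi\cdot\nabla\chi+\omega'\chi T\phi)\,dz\Big\rangle-\big\langle\omega\chi T\phi+a\,T\phi\,T\chi\big\rangle_{z=d}.\tag{8}$$
On $\chi$, the operator $T$ is taken with $(-\lambda,-\mu)$, which gives its transpose. Removing the factors $e^{\pm i\mu x}$, we regard $Q$ as a form on $X$. Its null vectors are smooth, because $T$ is bounded on every Sobolev space.

### Separating the singular part

Put
$$\lambda=-i\rho,\qquad\rho=\mu s,\qquad\sigma=c+s,\qquad s_*=c_g-c.$$
Then $\operatorname{Re}\lambda=\mu\operatorname{Im}s$. Define
$$\bar u(z)=\langle1/u\rangle^{-1},\qquad\tau=\int_0^x\frac{\bar u}{u}\,dx,\qquad\phi_n(z)=\langle\phi\,e^{-i(nk+\mu)\tau}\tau_x\rangle.$$
Since $u\partial_x=\bar u\partial_\tau$,
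$$T\phi=\frac{\tau_xe^{i\mu\tau}\phi_0}{\bar u-s}+T'\phi,\qquad T'\phi=\tau_x\sum_{n\ne0}\frac{\phi_ne^{i(nk+\mu)\tau}}{\bar u-\rho/(nk+\mu)}.$$
With $\beta=\mu-\rho/\bar u$ and $\theta=\tau(x)-\tau(x')$, the series sums to
$$T'\phi=\frac\phi u-\frac{\tau_xe^{i\mu\tau}\phi_0}{\bar u}+\frac{\rho\,\tau_x}{\bar u^2L}\int_{x-L}^xe^{i\mu\theta}\Big[\frac{iLe^{-i\beta\theta}}{1-e^{-i\beta L}}-\frac1\beta\Big](\phi\tau_x)(x')\,dx'.$$
The bracket equals $\sum_{n\neq0}e^{ink\theta}/(nk+\beta)$ and is analytic near $\beta=0$. So near $(\mu,\rho,\varepsilon)=0$, the operator $T'$ is smooth in $(\mu,\varepsilon)$ and holomorphic in $\rho$, in the $L^2$ operator norm and uniformly in $z$. The map $\phi\mapsto\phi_0$ from $X$ to $Y$ is also smooth in $(\mu,\varepsilon)$.

The rest of $T$ enters (8) only through the pair $\Sigma(s,\varepsilon)=(S,t)$, where
$$t=\frac1{\bar u(d)-s},\qquad S(f,\tilde f)=\int_0^d\frac{\omega'f\tilde f}{\bar u-s}\,dz-\omega(d)\,t\,f(d)\tilde f(d).$$
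Explicitly,
$$\begin{aligned}Q={}&\Big\langle\int_0^d(h_z\nabla\phi\cdot\nabla\chi+\omega'\chi T'\phi)\,dz\Big\rangle+S(\phi_0,\chi_0)\\&-\big\langle\omega\chi T'\phi+a\,(T'\phi+t\tau_xe^{i\mu\tau}\phi_0)(T'\chi+t\tau_xe^{-i\mu\tau}\chi_0)\big\rangle_{z=d}.\end{aligned}\tag{9}$$

**We now regard $\mu,\rho,\varepsilon$ and $\Sigma=(S,t)$ as independent variables**, with $S$ any bounded symmetric form on $Y$. The form (9) is smooth in all of them and holomorphic in $(\rho,\Sigma)$. At $\mu=\rho=\varepsilon=0$, its restriction to functions of $z$ alone is
$$Z_\Sigma(f,\tilde f)=\int_0^df'\tilde f'\,dz+S(f,\tilde f)-gt^2f(d)\tilde f(d).$$
For $\Sigma=\Sigma(s,0)$, integration by parts gives $Z_\Sigma(f,\tilde f)=D_{0,\sigma}\big(\frac f{U-\sigma},\frac{\tilde f}{U-\sigma}\big)$. This form is nondegenerate exactly when $B(\sigma)\neq0$.

**Lemma 5.** Let $\sigma_\infty$ be a real regular value of $U$, different from $U(0)$ and $U(d)$. As $\varepsilon\to0$ and $\sigma\to\sigma_\infty$ with $\operatorname{Im}\sigma>0$, $\Sigma(s,\varepsilon)$ converges in norm to a limit $\Sigma_\infty$ with $S_\infty$ compact. If $B(\sigma_\infty+i0)\ne0$, then $Z_{\Sigma_\infty}$ is nondegenerate.

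*Proof.* Take a cutoff $\varrho$ equal to one near $\{U=\sigma_\infty\}$ and supported in $(0,d)\cap\{U'\neq0\}$. A primitive of $\omega'/(\bar u-s)$ is
$$\Theta=\frac{\varrho\omega'}{\bar u'}\log(\bar u-s)+\int_0^z\Big[\frac{(1-\varrho)\omega'}{\bar u-s}-\Big(\frac{\varrho\omega'}{\bar u'}\Big)'\log(\bar u-s)\Big].$$
The logarithm converges almost everywhere and is bounded in $L^4$, so $\Theta$ converges in $L^2$. The first claim follows from
$$S(f,\tilde f)=(\Theta(d)-\omega(d)t)f(d)\tilde f(d)-\int_0^d\Theta\,(f\tilde f)'\,dz.\tag{10}$$

For the second claim take $\varepsilon=0$. Define $\mathcal V:Y\to Y$ by $(\mathcal Vf)'=\Theta f-\int_0^z\Theta f'$. These operators are compact and converge in norm. For a constant $b$, the equation $f-\mathcal Vf=bz$ means that $f''=\Theta'f$ and $f'(0)=b$.

The limit of $I-\mathcal V$ is injective. Indeed, a null vector $f$ vanishes up to the first point $z_1$ where $U=\sigma_\infty$. By Hardy's inequality, $f''=U''f/(U-\sigma_\infty)\in L^2$ near $z_1$. So $f$ is $C^1$ there and $|f''(z)|\le C\sup_{[z_1,z]}|f'|$. This forces $f=0$ beyond $z_1$. The argument repeats at the other such points.

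Consequently
$$f_\sigma=(I-\mathcal V)^{-1}z=(U(0)-\sigma)(U-\sigma)\int_0^z(U-\sigma)^{-2}$$
converges in $Y$, and in $C^1$ near $d$. A null vector of $Z_{\Sigma_\infty}$ is a multiple of the limit and satisfies $f'=(U't+gt^2)f$ at $d$. But
$$f_\sigma'(d)-(U'(d)t+gt^2)f_\sigma(d)=\frac{U(0)-\sigma}{U(d)-\sigma}B(\sigma)$$
has a nonzero limit. ∎

### The form at $\mu=0$ as a Hessian

As in the variational formulation of [20], let
$$\mathcal E(h,\Psi)=\Big\langle\int_0^d\Psi'(z)^2\,\frac{1+h_x^2}{2h_z}\,dz\Big\rangle-\frac g2\langle h^2\rangle_{z=d}.$$
Let $H(w,\tilde w)$ be the Hessian of $\mathcal E$ at $(h_\varepsilon,\int_0^zV_\varepsilon)$ in the directions $(w,s\langle w\rangle)$ and $(\tilde w,s\langle\tilde w\rangle)$.

**Lemma 6.** Let $\mu=\rho=0$ and $\Sigma=\Sigma(s,\varepsilon)$, with $s$ outside the range of $\bar u$. For $w,\tilde w\in X$ put $\phi=s\langle w\rangle-uw$ and $\chi=s\langle\tilde w\rangle-u\tilde w$. Then $Q(\phi,\chi)=H(w,\tilde w)$.

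*Proof.* Here $T\phi=\phi/u+s\tau_x\phi_0/(\bar u(\bar u-s))$. Substitution gives $T\phi=-w$, and likewise $T\chi=-\tilde w$. By density we may take $w,\tilde w$ smooth.

The functional $\mathcal E$ is kinetic minus potential energy for the flow defined by $\psi(x,h)=\Psi(z)$. A variation $(\tilde w,\tilde q(z))$ of $(h,\Psi)$ changes $\psi$ by $\tilde q-u\tilde w$. Green's formula and the identity $u\,\partial_N\psi=|\nabla\psi|^2$ give
$$d\mathcal E(\tilde w,\tilde q)=\Big\langle\int_0^d\Delta\psi\,(\Psi'\tilde w-h_z\tilde q)\,dz\Big\rangle+\big\langle\tilde q\,\partial_N\psi-(\tfrac12|\nabla\psi|^2+gh)\tilde w\big\rangle_{z=d}.\tag{11}$$
Now vary in the direction $(w,q)$, at fixed $(x,z)$.

- $\Delta\psi$ changes by $\Delta\phi+\omega'w/h_z$.
- $\partial_N\psi$ changes by $\partial_N\phi+\omega w+\partial_x(vw)$.
- $\frac12|\nabla\psi|^2+gh$ changes by $u(\partial_N\phi+\omega w)+aw$, by the steady form of (6).

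The Hessian is therefore
$$\Big\langle\int_0^d\big[-(h_z\Delta\phi+\omega'w)\chi+\omega(q'\tilde w-w_z\tilde q)\big]dz\Big\rangle+\big\langle(\partial_N\phi+\omega w)\chi-aw\tilde w\big\rangle_{z=d}.$$
For $q=s\langle w\rangle$ and $\tilde q=s\langle\tilde w\rangle$, the term $q'\tilde w-w_z\tilde q$ has mean zero. Green's formula then gives (8). ∎

## 5. Reduction to a $2\times2$ matrix

The form (9) has three structural properties.

**(Q1) Symmetry.** With $\Sigma$ fixed, reflection in $x$ replaces $(\mu,\rho)$ by $(-\mu,-\rho)$, and the shift by $L/2$ replaces $\varepsilon$ by $-\varepsilon$. This uses that $\tau-x$ is odd and periodic.

**(Q2) Translation mode.** At $\mu=\rho=0$ we have $Q(v,\cdot)=0$ for all $\varepsilon$ and all $\Sigma$.

To see this, note that $v=uh_x$ is odd. So $v_0=0$, and by parity $Q(v,\cdot)$ does not depend on $\Sigma$. We may thus use Lemma 6 with $s=0$. With $\tilde q=0$, (11) takes the same value at all translates of the wave. Hence $H(h_x,\cdot)=0$.

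**(Q3) Zero amplitude.** At $\varepsilon=0$ the Fourier modes decouple. On mode $n\ne0$ the form is $D_{nk+\mu,c'}\big(\frac f{U-c'},\frac{\tilde f}{U-c'}\big)$, where $c'=c+\rho/(nk+\mu)$.

Let $\Sigma_\infty$ be any parameter value with $S_\infty$ compact and $Z_{\Sigma_\infty}$ nondegenerate. At $(\mu,\rho,\varepsilon;\Sigma)=(0,0,0;\Sigma_\infty)$, the form $Q$ is symmetric and is coercive plus compact. By (Q3) its kernel is spanned by
$$e_1=\sqrt2\,V\xi\cos kx,\qquad e_2=\sqrt2\,V\xi\sin kx.$$
So for all nearby parameters $Q$ is invertible on the $L^2$-orthogonal complement $X'$ of $e_1,e_2$. Let $M(\mu,\rho,\varepsilon;\Sigma)$ be the $2\times2$ Schur complement. It is smooth, and holomorphic in $(\rho,\Sigma)$. The form $Q$ has a null vector exactly when $\det M=0$.

By (Q1), $M$ is even in $\varepsilon$. In $(\mu,\rho)$, its diagonal entries are even and its other entries are odd. Since $v=-\varepsilon kV\xi\sin kx+O(\varepsilon^2)$, (Q2) gives the exact vanishing
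$$M_{22}(0,0,\varepsilon;\Sigma)=0.\tag{12}$$

At $\varepsilon=0$, let $F_\pm$ be the Schur complements on the modes $n=\pm1$. Each vanishes when $c'=c(k\pm\mu)$, and its derivative in $c'$ at the base point is $A$. Hence
$$F_\pm=\alpha_\pm(\mu,\rho)\big[kc\pm(\mu c+\rho)-\Omega(k\pm\mu)\big],\qquad\alpha_\pm(0,0)=\alpha:=A/k,\tag{13}$$
with $\alpha_\pm$ analytic. In the basis $e_1,e_2$, still at $\varepsilon=0$,
$$M_{11}=M_{22}=\tfrac12(F_++F_-),\qquad M_{12}=-M_{21},\qquad M_{12}M_{21}=\tfrac14(F_+-F_-)^2.\tag{14}$$
As the parameters tend to $(0,0,0;\Sigma_\infty)$, we have $M_{11}=o(1)$, and $M_{22}=O(\mu^2+|\rho|^2)$ by (12) and parity. Therefore
$$\det M=-\alpha^2(\rho-\mu s_*)^2+o(\mu^2+|\rho|^2).\tag{15}$$

## 6. The amplitude coefficient

Assume (H), and let $\Sigma_*$ be the limit in Lemma 5 for $\sigma_\infty=c_g$.

**Lemma 7.** $M_{11}(0,0,\varepsilon;\Sigma_*)=-2\alpha\nu\,\varepsilon^2+O(\varepsilon^4)$.

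*Proof.* By (14) and evenness, $M_{11}(0,0,\varepsilon;\Sigma)/\varepsilon^2$ is smooth in $(\varepsilon,\Sigma)$ and even in $\varepsilon$. It therefore suffices to fix $s$ near $s_*$ with $\operatorname{Im}s>0$, take $\Sigma=\Sigma(s,\varepsilon)$, and prove
$$M_{11}=\varepsilon^2\big[K-\ell(\zeta)-\tfrac12\mathcal M(\sigma)\big]+O(\varepsilon^3).\tag{16}$$
The lemma follows on letting $s\to s_*$ in the coefficient.

*Expansion of the energy.* Write $h=z+\eta$, with $\eta=\varepsilon w_1+\varepsilon^2\eta_2+O(\varepsilon^3)$. Here $w_1=\xi\cos kx$, and we also put $w_2=\xi\sin kx$. We have
$$\frac{1+\eta_x^2}{2(1+\eta_z)}=\frac{1-\eta_z}2+\frac{\eta_x^2+\eta_z^2}2\,(1-\eta_z+\eta_z^2-\cdots).$$
The cubic and quartic parts of $\mathcal E$ at $\Psi'=V$ are thus
$$\mathcal E_3=-\tfrac12\Big\langle\int V^2\eta_z(\eta_x^2+\eta_z^2)\Big\rangle,\qquad\mathcal E_4=\tfrac12\Big\langle\int V^2\eta_z^2(\eta_x^2+\eta_z^2)\Big\rangle.$$
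Let $\mathcal C=d^3\mathcal E_3$. Averaging trigonometric products gives, for $\chi\in Y$,
$$\mathcal C(w_1,w_1,\chi\cos2kx)=\mathcal C(w_1,w_2,\chi\sin2kx)=-\mathcal C(w_2,w_2,\chi\cos2kx)=-\tfrac14\ell(\chi),$$
$$\mathcal E_4(a_1w_1+a_2w_2)=\tfrac1{16}K\,(a_1^2+a_2^2)^2.$$
By (11), $d\mathcal E(\chi\cos2kx,0)=0$ at the wave. At order $\varepsilon^2$, this says that the $\cos2kx$ coefficient of $\eta_2$ is $\zeta$.

*First-order correctors.* Expand $H=H_0+\varepsilon H_1+\varepsilon^2H_2+O(\varepsilon^3)$. Then $H_0(w_j,\cdot)=0$ and
$$H_1(w_j,\tilde w)=\mathcal C(w_1,w_j,\tilde w)+2s\int_0^dV\langle\tilde w_z\rangle\langle w_{1x}w_{jx}+w_{1z}w_{jz}\rangle\,dz.$$
Only the modes $0,\pm2$ of $\tilde w$ contribute. For $\chi=\chi(z)$ we get $H_1(w_1,\chi)=\frac12\int G_\sigma\chi'$ and $H_1(w_2,\chi)=0$. The equations $H_0(\hat w_j,\cdot)=-H_1(w_j,\cdot)$ are therefore solved by
$$\hat w_1=b(z)+2\zeta\cos2kx,\qquad\hat w_2=2\zeta\sin2kx,\qquad\text{where}\quad D_{0,\sigma}(b,\chi)=-\tfrac12\int G_\sigma\chi'.$$
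The last equation reads $(U-\sigma)^2b'+G_\sigma/2=gb(d)$. It gives $b(d)=-I_1/(2B)$ and $D_{0,\sigma}(b,b)=\mathcal M/4$.

*The Schur complement.* If $\phi\in a_je_j+X'$, then
$$Q(\phi,\phi)=a_j^2M_{jj}+O\big(\|Q(\phi,\cdot)\|^2\big).$$
Apply this to the function $\phi$ that corresponds to $w_j+\varepsilon\hat w_j$ in Lemma 6. It has the parity of $e_j$, with $a_j^2=\frac12+O(\varepsilon)$ and $Q(\phi,\cdot)=O(\varepsilon^2)$. Hence
$$\tfrac12M_{jj}=\varepsilon^2\big[H_2(w_j,w_j)-H_0(\hat w_j,\hat w_j)\big]+O(\varepsilon^3).$$
Subtract the case $j=2$ from the case $j=1$. The contributions to the bracket are as follows.

- The mean of $\eta_2$ and the correction to $V_\varepsilon$ contribute equally for $j=1,2$, and cancel.
- The second harmonic of $\eta_2$ contributes $-\ell(\zeta)/2$.
- The quartic term contributes $(12-4)K/16=K/2$.
- The correctors contribute $-D_{0,\sigma}(b,b)=-\mathcal M/4$.

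Since $M_{22}=0$ by (12), this proves (16). ∎

## 7. Proof of Theorem 1

### The quadratic factor

Keep $\Sigma$ as an independent parameter near $\Sigma_*$. By (12) and parity,
$$\mathcal D(s,\mu,\varepsilon;\Sigma)=\mu^{-2}\det M(\mu,\mu s,\varepsilon;\Sigma)$$
extends smoothly to $\mu=0$. It is holomorphic in $(s,\Sigma)$, even in $\mu$, and even in $\varepsilon$. At $\mu=\varepsilon=0$ it equals $-\alpha^2(s-s_*)^2$.

For small $(\mu,\varepsilon)$ it therefore has exactly two zeros in a fixed disc about $s_*$. Their symmetric functions are contour integrals. So
$$\mathcal D=\mathcal U\cdot\big[(s-p)^2-\Delta\big],$$
where $\mathcal U$ does not vanish and equals $-\alpha^2$ at $\mu=\varepsilon=0$. The functions $p$ and $\Delta$ of $(\mu,\varepsilon;\Sigma)$ have the same regularity and evenness as $\mathcal D$.

At $\varepsilon=0$, (13) shows that the zeros are the real numbers $-c\pm(\Omega(k\pm\mu)-\Omega(k))/\mu$. Consequently
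$$p=p_0(\mu)+\varepsilon^2p_1(\mu,\varepsilon;\Sigma),\qquad\Delta=\Delta_0(\mu)+\varepsilon^2\Delta_1(\mu,\varepsilon;\Sigma).\tag{17}$$
Here $p_1$ and $\Delta_1$ are smooth, while $p_0=s_*+O(\mu^2)$ and $\Delta_0=\frac14\Omega''^2\mu^2+O(\mu^4)$ are real.

Now take $s=s_*$ and $\Sigma=\Sigma_*$, and let $\mu\to0$. By (13), (14) and evenness in $\varepsilon$, the limit of $M_{22}/\mu^2$ is $-\alpha\Omega''/2+O(\varepsilon^2)$. The limits of $M_{12}/\mu$ and $M_{21}/\mu$ are $O(\varepsilon^2)$. Lemma 7 then gives $\mathcal D(s_*,0,\varepsilon;\Sigma_*)=\alpha^2\Gamma\varepsilon^2+O(\varepsilon^4)$. Therefore
$$\Delta_1(0,0;\Sigma_*)=\Gamma.\tag{18}$$

### Parts (a) and (b)

Let $\mathbb D^+=\{|s-s_*|<r,\ \operatorname{Im}s>0\}$, and substitute $\Sigma=\Sigma(s,\varepsilon)$ in $p$ and $\Delta$. They become holomorphic functions of $s\in\mathbb D^+$. The unstable eigenvalues in the disc of the theorem correspond exactly to the solutions of $(s-p)^2=\Delta$ in $\mathbb D^+$.

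By Lemma 5 and (18), $|\Delta_1-\Gamma|$ is as small as we wish on $\mathbb D^+$ once $r,\varepsilon_0,\mu_0$ are small.

- In case (a), $|\operatorname{Im}\Delta|\ge\frac12|\operatorname{Im}\Gamma|\varepsilon^2$ and $|\Delta|\le C(\varepsilon^2+\mu^2)$.
- In case (b), $\operatorname{Re}\Delta\le\frac12\Gamma\varepsilon^2$ in the stated range of $\mu$.

In both cases $\Delta\notin[0,\infty)$. The root $\sqrt\Delta$ with positive imaginary part is then holomorphic in $s$, and
$$\operatorname{Im}\sqrt\Delta\ge\frac{\varepsilon^2}{C(|\varepsilon|+\mu)},\qquad|\operatorname{Im}p|\le C\varepsilon^2,\qquad|p\pm\sqrt\Delta-s_*|\le C(|\varepsilon|+\mu).$$
Keep $r$ fixed and decrease $\varepsilon_0,\mu_0$. Then $p-\sqrt\Delta$ lies in the lower half-plane, while $\Phi=p+\sqrt\Delta$ maps $\mathbb D^+$ into a compact subset of $\mathbb D^+$.

Choose a convex contour in $\mathbb D^+$ surrounding this subset. Deforming $\Phi$ linearly to a constant shows that $s-\Phi(s)$ has winding number one along the contour. So $\Phi$ has exactly one fixed point, and this gives the unstable eigenvalue.

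As $(\varepsilon,\mu)\to0$ the fixed point tends to $s_*$, so $\Delta_1\to\Gamma$ there. Thus $\Delta=(1+o(1))\Delta^0$. In case (a) we also have $\operatorname{Im}\Delta=(1+o(1))\operatorname{Im}\Delta^0$, and $\arg\Delta^0$ stays away from $\pm\pi$. There we use $\operatorname{Im}\sqrt\Delta=|\operatorname{Im}\Delta|/(2|\operatorname{Re}\sqrt\Delta|)$. In both cases
$$\operatorname{Im}\sqrt\Delta=(1+o(1))\big|\operatorname{Im}\sqrt{\Delta^0}\big|.$$
Since $\operatorname{Im}p=o(\operatorname{Im}\sqrt\Delta)$, the growth rate follows.

### Part (c)

Now $\Sigma(s,\varepsilon)$ is holomorphic in a full disc about $s_*$, and smooth and even in $\varepsilon$. Substitute it in $\mathcal D$ before factoring. We obtain (17) and (18) with $p$ and $\Delta$ depending only on $(\mu,\varepsilon)$.

For real $s$, the number $Q(\phi,\bar\phi)$ is real. So $M$ is Hermitian and $\mathcal D$ is real, and hence $p$ and $\Delta$ are real. Evenness gives the stated remainders. It also gives $\partial_\mu\Delta=\mu(\Omega''^2/2+o(1))>0$, which yields the threshold $\mu_*$. ∎

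## 8. Proof of Theorem 2

*Zeros of $B$.* We first show that $B$ has no zeros with $\operatorname{Im}\sigma>0$; compare [21]. As a function of $U$, the density $1/|U'|$ is monotone. It is therefore a positive superposition of indicator functions of intervals with a common endpoint $u_0$. Integrating over each interval gives
$$(u_0-\sigma)I_0(\sigma)=\int\frac{|u'-u_0|}{u'-\sigma}\,d\mathfrak m(u')$$
for a positive measure $\mathfrak m$. The right side has nonnegative imaginary part, whereas $\operatorname{Im}(u_0-\sigma)<0$. So $gI_0\ne1$. Moreover $B(\sigma+i0)\neq0$ in the interior of the range of $U$, by the computation leading to (5).

*The contradiction argument.* Suppose the theorem fails. Then there are normal modes with $\operatorname{Re}\lambda>0$ along a sequence $(\varepsilon,\mu,\lambda)\to0$. We may assume that $\sigma=c+i\lambda/\mu$ converges to a point $\sigma_\infty$ of the closed upper half-plane, or to $\infty$. Theorem 1(c) excludes $\sigma_\infty=c_g$. Hence $|\rho-\mu s_*|\ge C^{-1}(\mu+|\rho|)$.

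Whenever $\Sigma(s,\varepsilon)$ converges in norm to a limit with nondegenerate $Z$, (15) gives $\det M\ne0$, a contradiction. We go through the possible limits.

**Case 1: $\sigma_\infty$ is finite, differs from $U(0)$ and $U(d)$, and $B(\sigma_\infty+i0)\neq0$.** Use Lemma 5, or plain continuity if $\sigma_\infty$ is outside the range of $U$.

**Case 2: $\sigma_\infty=\infty$.** Then $\Sigma\to0$, and $Z=\int f'\tilde f'$ is nondegenerate.

**Case 3: $\sigma_\infty=U(0)$.** Formula (10) with $\varrho=1$ still gives norm convergence. A null vector $f$ of the limit form lies in $H^2$, by Hardy's inequality. Its Wronskian with $U-U(0)$ is constant and vanishes at $0$. So $f$ is a multiple of $U-U(0)$. The condition $f'=(U't+gt^2)f$ at $d$ then forces $f=0$.

**Case 4: $\sigma_\infty=U(d)$.** Here $t\to\infty$. In (9) make the invertible substitution
$$\phi\mapsto\phi+(t^{-1}-1)\,\phi_0(d)\,\frac zd\,e^{i\mu\tau},$$
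and the corresponding one for $\chi$. It leaves $\phi_n$ unchanged for $n\neq0$. It replaces $\phi_0$ by $J\phi_0$, where $Jf=f+(t^{-1}-1)f(d)z/d$.

In the new form, $t$ is replaced by $1$ in the last line of (9), $S$ is replaced by $S(J\cdot,J\cdot)$, and the Dirichlet term is polynomial in $t^{-1}$. Take $(S(J\cdot,J\cdot),t^{-1})$ as the independent parameter. Properties (Q1)–(Q3) persist, so Section 5 applies.

In (10) with $\varrho=1$ we have $\Theta(d)=O(\log|t|)$, and $(Jf)(d)=f(d)/t$. So the new parameter converges in norm. With $f^\circ=f-f(d)z/d\in H_0^1$, the limiting form on the zero mode is
$$\int_0^d\Big(f^{\circ\prime}\tilde f^{\circ\prime}+\frac{U''f^\circ\tilde f^\circ}{U-U(d)}\Big)dz-gf(d)\tilde f(d).$$
A null vector has $f(d)=0$. As in Case 3, it is a multiple of $U-U(d)$, so $f(0)=0$ forces $f=0$. Thus (15) applies.

**Case 5: $\sigma_\infty$ is real, outside the range of $U$, and $B(\sigma_\infty)=0$.** The kernel of $D_{0,\sigma_\infty}$ is spanned by $b=\int_0^z(U-\sigma_\infty)^{-2}$. Add the even vector $e_3=(U-\sigma_\infty)b$ to $e_1,e_2$, and form the $3\times3$ Schur complement with $\rho=\mu s$ and $\Sigma=\Sigma(s,\varepsilon)$.

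By (Q1) and (Q2), its second row and column are divisible by $\mu$, and $M_{22}$ is divisible by $\mu^2$. So $\mu^{-2}\det M$ is smooth, holomorphic in $s$, and real for real $s$. At $\mu=\varepsilon=0$ it equals $-\alpha^2(s-s_*)^2M_{33}(s)$.

The zero of $M_{33}$ is simple, because its derivative there is $2\int(\sigma_\infty-U)b'^2\ne0$. For small $(\mu,\varepsilon)$ there is thus exactly one nearby zero, and by conjugation symmetry it is real. This contradicts $\operatorname{Im}s>0$.

By the first paragraph, these cases are exhaustive. ∎

## 9. Proofs of the corollaries

### Corollary 3(i)

On $(\max U,\infty)$, $I_0$ decreases from $\infty$ to $0$. So $m(0,c_0)=0$ for a unique $c_0>\max U$. Evaluate $A$, $A_1=\int V^2\xi^2$ and $A_2=\int V^2\xi'^3$ at $(k,c)=(0,c_0)$. All three are positive, since $\xi'=g/V^2$ there.

Near this point, $m=A_1\kappa^2+A(\sigma-c_0)$ up to terms quadratic in $(\kappa^2,\sigma-c_0)$. As $k\to0$ it follows that $c_g\to c_0$ and
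$$\Omega''\sim-6A_1k/A,\qquad m(2k,c)\sim3A_1k^2,\qquad m(0,c_g)\sim-3A_1k^2.$$
The minimizer $\xi_{\kappa,\sigma}$ is $D_{\kappa,\sigma}$-orthogonal to $H_0^1$, where the form is coercive. So the solution of $D_{\kappa,\sigma}(f,\cdot)=l$ satisfies
$$l(f)=l(\xi_{\kappa,\sigma})^2/m(\kappa,\sigma)+O(\|l\|^2).$$
Taking $l=\ell$ gives $\ell(\zeta)\sim3A_2^2/(4A_1k^2)$. Taking $l(\chi)=\int G\chi'$ gives $\mathcal M\sim-3A_2^2/(A_1k^2)$. Since $K$ is bounded, $\Gamma\to9A_2^2/(4A^2)>0$. ∎

### Corollary 3(ii)

Normalize $g=k=1$, shift the interval to $[-d,0]$, and take $U(0)=0\ge U$. It suffices to prove the conclusions far along any sequence with $d\to\infty$ and $\|U'\|_\infty\to0$.

For complex $(\kappa,\sigma)$ near $(1,1)$, the function $W=\sigma-U$ satisfies $|W|\ge\frac12$. With $f=\varphi/W$,
$$\int W^2(f'^2+\kappa^2f^2)=\int\Big[\Big(\varphi'-\frac{W'}W\varphi\Big)^2+\kappa^2\varphi^2\Big]=\int(\varphi'^2+\kappa^2\varphi^2)+o(1)\|\varphi\|_{H^1}^2.$$
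By Lax–Milgram, $m$ extends holomorphically and tends uniformly to $\sigma^2\kappa-1$. So a root $c$ exists, and
$$c\to1,\qquad c_g\to\tfrac12,\qquad\Omega''\to-\tfrac14.$$
In particular $c_g>\max U$ and (H) holds.

Now let $W=c-U$. The same estimate gives $W\xi-e^z\to0$ in $H^1$. We have $W\xi'=(W\xi)'-W'\xi$ and $(W\xi')'=W\xi-W'\xi'$, so also $W\xi'-e^z\to0$ in $H^1$. Both convergences therefore hold in $L^2\cap L^4$.

The functions $1/W$ and $1/(c_g-U)$ are bounded, and tend locally uniformly to $1$ and $2$. By (4), $G+2e^{2z}\to0$ in $L^1\cap L^2$. Hence
$$A\to2,\quad K\to1,\quad I_1\to-4,\quad I_2\to4,\quad I_0\to\infty,\quad\mathcal M\to4.$$
In the variable $\varphi$, the functional $\ell$ is $2\varphi(0)+o(1)\|\varphi\|_{H^1}$. The form $D_{2,c}$ differs by $o(1)$ from the coercive form $\int(\varphi'^2+4\varphi^2)-\varphi(0)^2$. Thus $W\zeta-\frac12e^{2z}\to0$ in $H^1$, and $\ell(\zeta)\to1$. By (1), $\nu\to\frac12$ and $\Gamma\to-\frac18$. ∎

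### Corollary 4

For $U_\gamma$ we have $\xi=c\sinh z/((c-U)\sinh d)$, and the dispersion relation is $c^2\kappa\coth(\kappa d)-\gamma c=1$. Its positive root defines $c$, $c_g$ and $\Omega''$ as analytic functions of $\gamma\in\mathbb R$, with $c_g<c$.

For $\gamma>0$, the inequality $c>\gamma d$ holds exactly when $\gamma<\gamma_d$, and $c=\gamma d$ at $\gamma_d$. So $c_g<\gamma d<c$ just below $\gamma_d$. At $\gamma=0$ we have $\Omega''<0$. Hence $\Omega''$ has finitely many zeros in $[0,\gamma_d]$.

We show the same for $\Lambda$. The critical level is $z_1=d-c_g/\gamma$. By (4), the integrand in (3) equals $\gamma^{-1}\big[(R-R(z_1))/(U-c_g)\big]'$. Also $R=(c/\sinh d)^2\hat R$, where
$$\hat R(z)=-1+\frac{\gamma\sinh2z}{c-U}-\frac{\gamma^2\sinh^2z}{(c-U)^2}.$$
Therefore
$$\frac{\sinh^2d}{c^2}\,c_g(\gamma d-c_g)\,\Lambda=\big[d+c_g(\gamma d-c_g)\big]\hat R(z_1)+\frac{c_g-(\gamma d-c_g)\hat R(d)}\gamma.$$
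Since $c-U(z_1)=c-c_g>0$, the right side is analytic for all $\gamma>0$.

Let $\gamma\downarrow0$ in this expression. The bracket tends to $d-c_g^2$, which is positive because $0<c_g<c=\sqrt{\tanh d}$ at $\gamma=0$. Moreover
$$\hat R(z_1)\le\frac{\gamma\sinh(2d-2c_g/\gamma)}{c-c_g},$$
which tends to $-\infty$ exponentially in $1/\gamma$. The remaining term is $O(1/\gamma)$. So the right side is nonzero near $\gamma=0$, and has finitely many zeros in $(0,\gamma_d]$.

Fix $\gamma$ with $c_g<\gamma d<c$ and $\Omega''\Lambda\ne0$, and let $U\to U_\gamma$ in $C^1$. Then $c$, $c_g$, $\Omega''$ and the unique critical level converge, and $\xi$ converges in $C^2$. By (4) the integrand in (3) is uniformly bounded, so $\Lambda$ converges too.

If $U''(z_1)\neq0$, then (5) gives $B(c_g+i0)\ne0$. Hence (H) holds for $U$ close to $U_\gamma$, and (2) gives $\operatorname{Im}\Gamma\neq0$. ∎
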